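\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\TT}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\Or}{\mathcal O}
\newcommand{\HH}{\mathbf H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\FP}{\mathcal{FP}^{\mm}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\LG}{\mathrm{LG}}

\begin{document}
\title[Hodge types of Feynman periods]{Hodge types of Feynman periods, and the extremal role of $\phi^4$ theory}
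\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Hodge type $(p,q)$ with $p\neq q$ in the ring of massless motivic Feynman periods satisfies $p,q\geq 8$. This holds for all graphs, numerators and even dimensions. The periods on the boundary, of type $(p,8)$ with $p>8$, are rational linear combinations of primitive amplitudes of four-dimensional $\phi^4$ theory. The coaction conjecture of Panzer and Schnetz follows for Galois conjugates of these types, to all loop orders.
\end{abstract}
\maketitle

\subsection{Motivation}
The numbers produced by massless quantum field theory are built from integrals
\begin{equation}\label{intro}
\int_{\sigma_G}\frac{P(\alpha)\,\Omega_G}{\Psi_G^{\,a}},
\end{equation}
where $\Psi_G$ is the Kirchhoff polynomial of a graph $G$. Brown \cite{Br} placed motivic versions of all such convergent integrals in a ring $\FP_{0,0}$, which carries an action of the cosmic Galois group. Inside it lies the span $\FP_{\phi^4}$ of the amplitudes $I_G^{\mm}$ of primitive log-divergent graphs with all degrees at most four. Their integrand is $\omega_G=\Omega_G/\Psi_G^2$. Panzer and Schnetz conjectured that $\FP_{\phi^4}$ is stable under the Galois group (\cite[Conjecture 1.3]{PS}, \cite[Conjecture 2]{Br}).

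Two questions lie behind this conjecture. Which motives can occur in a Feynman period? And what distinguishes the periods of $\phi^4$ theory from the others? The definition of $\FP_{0,0}$ refers neither to four dimensions nor to vertices of degree four. The small graphs principle of \cite{Br} treats the first question one weight at a time, by a computation which grows with the weight. Here we prove two statements which hold in all weights, one for each question.

\subsection{Statement of results}
The ring $\FP_{0,0}$ has a weight filtration $W$ and a Hodge filtration $F$, and hence Hodge types. For example, $\zeta^{\mm}(3)$ has weight $6$ and type $(3,3)$. Polylogarithmic numbers involve only types $(p,p)$. Other types do occur \cite{BD}, and graph hypersurfaces are arbitrarily complicated in the Grothendieck ring \cite{BB}.

\begin{thm}\label{thmA}
If $(p,q)$ is a Hodge type of $\FP_{0,0}$ and $p\ne q$, then $p,q\geq 8$.
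\end{thm}

Thus every simple Hodge structure occurring in a massless Feynman period is either Tate, or of the form $M(-8)$ with $M$ effective. In particular, all Feynman periods of weight at most $16$ are mixed Artin--Tate in the sense of \cite[\S7.4]{Br}.

For $p>8$, call the elements of
$$\mathcal E_p=F^p\FP_{0,0}\cap W_{p+8}\FP_{0,0}$$
\emph{extremal}. By theorem \ref{thmA}, the dimension of $\mathcal E_p$ is the Hodge number $h^{p,8}$ of $\FP_{0,0}$.

\begin{thm}\label{thmB}
For $p>8$, the $\Q$-vector space $\mathcal E_p$ has a basis consisting of amplitudes $I^{\mm}_G$ of primitive log-divergent $\phi^4$ graphs with $(p+3)/2$ loops. In particular it vanishes if $p$ is even.
\end{thm}

A condition stated purely in Hodge theory therefore selects the dimension of space-time, the degree of the interaction and the Feynman rules.

\begin{cor}\label{corC}
Let $R\subset\FP_{0,0}$ be a representation of the cosmic Galois group, for instance the span of the conjugates of a $\phi^4$ amplitude. For every $p>8$, the subspace $F^pR\cap W_{p+8}R$ has dimension $h^{p,8}(R)$ and is contained in $\FP_{\phi^4}$.
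\end{cor}

This does not settle the full coaction conjecture. Nor do we prove that the bound $8$ is attained, that is, that some $\mathcal E_p$ is non-zero. Point counts indicate that this happens at eight loops. Both points are discussed in \S\ref{secfinal}.

\subsection{The origin of the number eight}
We add a vertex at infinity to $G$, and replace the Laplacian by a symmetric matrix with arbitrary diagonal, taken up to rescaling of the vertices. The cohomology of the complement of a symmetric determinant is made of layers supported in coranks $0,1,3,5,\ldots$. On any graph, the layers of corank at most $3$ are governed by configurations of points on a line, and are therefore Tate. The layer of corank $5$ raises the lower bound for $p+q$ by $3$ and lowers the upper bound for $p$ by $6$. Adding the vertex accounts for one Tate twist, which leaves $q\geq3+6-1$.

These estimates survive arbitrary restriction. They need no information on the singularities of graph hypersurfaces.

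\subsection{Contents}
In \S\ref{secprelim} we fix notation and state a theorem about a single graph. In \S\ref{secdet} we study symmetric determinants. The lower bound is proved in \S\ref{seccomp}, and the case of equality is analysed in \S\ref{secdeg} and \S\ref{secforms}. In \S\ref{secperiods} we pass to motivic periods. The appendix contains an estimate needed for bipartite graphs.

\subsection{Relation to other work}
\begin{itemize}
\item The closest earlier constraint is in \cite[\S8.3]{Br}, where the Tate property is obtained up to weight about ten from computations with small graphs.
\item The vertex at infinity is a parametric form of the completion of Broadhurst--Kreimer and Schnetz, see \cite{Census}. Symmetric matrices with prescribed zeros appear in this subject in \cite{St,BB}, and kernel incidence varieties in \cite{BEK}.
\item The bound $p\leq N-3$ below corresponds to the divisibility which defines the $c_2$-invariant \cite{K3}. Its relation to the form $\omega_G$ was found for certain graphs in \cite{BD}. Our exclusion of subdivergences parallels the vanishing of $c_2$ in \cite{BSY}.
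\item Filtrations on the localisation at a determinant are studied in \cite{LY}. We claim no novelty for proposition \ref{proplayers}, which we deduce from \cite{LR}.
\end{itemize}

\section{Graphs, periods and Hodge types}\label{secprelim}

\subsection{Types}
Let $H$ be a mixed Hodge structure, or a filtered colimit of such. Deligne's decomposition $H_\C=\bigoplus I^{p,q}H$ is exact and compatible with tensor products. A \emph{type} of $H$ is a pair $(p,q)$ with $I^{p,q}H\neq0$. Its \emph{width} is $|p-q|$. It is \emph{off-diagonal} if the width is positive, and by Hodge symmetry we then take $p>q$. We call $H$ \emph{Hodge--Tate} if it has no off-diagonal types. The widths of $H^*_c(X)$ are at most $\dim X$.

We use mixed Hodge modules \cite{Sa}, with $\Q_X$ placed in degree zero. For $X$ smooth it is pure of weight zero. By Artin vanishing, $H^{\dim X}(X,-)$ is right exact on constructible sheaves when $X$ is affine.

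\subsection{Graphs}
Let $G$ be connected, with $N$ edges, vertex set $V$ and rank $r=|V|-1$. Its loop number is $N-r$. Put $x_e=1/\alpha_e$. Then
$$\Theta_G(x)=\Psi_G(1/x)\prod_e x_e$$
is the determinant of the reduced Laplacian, a symmetric $r\times r$ matrix which is linear in $x$. For an edge subgraph $\gamma$, write $N_\gamma$ for its number of edges and $r_\gamma$ for its rank. The graph $G$ is primitive log-divergent if and only if $N=2r$, and $N_\gamma<2r_\gamma$ for all non-empty $\gamma\subsetneq G$.

Let $\TT_G=\Gm^N/\Gm$, let $U_G\subset\TT_G$ be the complement of $\Psi_G=0$, and put
$$H(G)=H^{N-1}(U_G).$$
The variety $U_G$ is smooth and affine of dimension $N-1$. A disconnected graph may be replaced by a connected one with the same polynomial. Call $G$ \emph{reduced} if it is simple and $2$-connected, and all its degrees are at least $3$.

\subsection{Motivic periods}\label{ssmot}
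We recall the following from \cite[\S\S5--7, \S9]{Br} and \cite[\S2]{Notes}. There is a smooth toric compactification $P^G$ of $\TT_G$, with boundary $D$, such that the closure $Y_G$ of $\Psi_G=0$ contains no orbit. For each orbit $O$ one has $O\setminus Y_G=\prod_iU_{\gamma_i}$, where the $\gamma_i$ are minors of $G$. The graph motive is
$$\mot_G=H^{N-1}(P^G\setminus Y_G,\ D\setminus Y_G).$$
The map $\omega\mapsto[\mot_G,\sigma_G,\omega]^{\mm}$ is the de Rham realisation of a morphism from $\mot_G$ to an ind-object in the category of realisations. Its kernel is the largest subobject on which $\sigma_G$ vanishes. The ring $\FP_{0,0}$ is the sum of the images. The face maps $\bigotimes_i\mot_{\gamma_i}\to\mot_G$ preserve motivic periods.

The next four sections prove the following theorem.

\begin{thm}\label{thmgraph}
Let $G$ be simple and connected.

(i). Every off-diagonal type $(p,q)$ of $H(G)$ satisfies $8\leq q<p\leq N-3$.

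(ii). Suppose that $G$ is reduced and that $(p,8)$ is a type of $H(G)$, with $p>8$. Then $G$ is a primitive log-divergent $\phi^4$ graph and $p=N-3$. The class $[\omega_G]$ lies in $I^{p,8}\mot_G$, and its image spans $I^{p,8}H(G)$.
\end{thm}

\section{Symmetric determinants}\label{secdet}

\subsection{The weight filtration}
Let $S$ be a space of symmetric matrices of some fixed size. Let $Y_s\subset S$ be the locus of corank at least $s$. It has codimension $s(s+1)/2$. Write $\IC_s$ for its intersection complex, normalised to be generically $\Q$ in degree zero. The map
$$\rho_s:\{(B,\Pi):\ \dim\Pi=s,\ \Pi\subset\ker B\}\longrightarrow Y_s$$
is a resolution whose fibres are Grassmannians. By the decomposition theorem, $\IC_s$ is a summand of $R\rho_{s*}\Q$. Hence its cohomology sheaves are constant on each corank stratum. They vanish in odd degrees and have type $(i,i)$ in degree $2i$. The sheaf in degree zero is $\Q_{Y_s}$.

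Let $j:S\setminus Y_1\to S$ be the inclusion and put $\K=Rj_*\Q$. Write ${}^\vee$ for Verdier duality on a smooth variety, normalised so that $\Q^\vee=\Q$.

\begin{prop}\label{proplayers}
The graded pieces of the weight filtration of $\K$ are $\K_0=\Q$ and complexes $\K_k$ of weight $k\geq1$, where
$$\K_k^\vee=\IC_{2k-1}\big(-k(k-1)\big)[-k(2k-1)].$$
\end{prop}

\begin{proof}
At a point of corank $s$, the stalk of $\IC_{2k-1}$ has Poincar\'e polynomial
$$\sum_i\dim \mathcal H^{2i}\,t^i=\binom{\lceil s/2\rceil}{k}_{t^2}.$$
This is the symmetric case of the theorem on de Rham cohomology in the introduction of \cite{LR}. The Gaussian binomial theorem gives
$$\sum_{k\geq0}(-1)^kt^{k(k-1)}\binom{m}{k}_{t^2}=0\qquad\text{for }m\geq1.$$
Classes in the subgroup of the Grothendieck group spanned by the Tate twists of the $\IC_s$ are determined by their stalks. This subgroup contains $[j_!\Q]$, so $[j_!\Q]=\sum_k[\K_k^\vee]$. After a shift by $\dim S$, the complex $j_!\Q$ is a mixed Hodge module and the displayed complexes are simple Hodge modules. They are therefore its composition factors. The $k$th has weight $2k(k-1)-k(2k-1)=-k$. Now dualise.
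\end{proof}

Write $\K_{\leq k}$ and $\K_{\geq k}$ for the steps and quotients of this filtration. Let $f:X\to S$ be any morphism from a smooth variety. For a complex $\mathcal N$ on $S$, abbreviate
$$H^m(X,\mathcal N)=H^m\big(X,(f^*\mathcal N^\vee)^\vee\big).$$
The coefficient is a shift and twist of $f^!\mathcal N$. So there are Gysin sequences for smooth closed subvarieties of $X$, and $H^m(X,\K)=H^m(X\setminus f^{-1}Y_1)$. Every type $(p,q)$ of $H^m(X,\K_k)$ satisfies
\begin{align}
p+q&\geq m+k,\label{wt}\\
p,q&\leq \dim X-k(k-1).\label{hodge}
\end{align}
The first holds because $f^!$ and direct images do not lower weights. For the second, the group is dual to $H_c^*(X,f^*\K_k^\vee)(\dim X)$, and the cohomology sheaves of $f^*\K_k^\vee$ are, on each corank stratum, sums of $\Q(-i)$ with $i\geq k(k-1)$.

The space $S$ is the big cell of a Lagrangian Grassmannian. Corank extends to the latter as the dimension of the intersection with a fixed Lagrangian. Its stratification has the same transversal slices and the same resolutions. Everything above therefore applies to maps into a Lagrangian Grassmannian.

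\subsection{The first three layers}
\begin{lem}\label{lemtate}
Let $L\subset S$ be defined by the vanishing of some off-diagonal entries and of some entire rows.

(i). For $s=1,2$, the variety $\rho_s^{-1}(L)$ is a vector bundle over each matroid stratum of the Grassmannian of $s$-planes $\Pi$.

(ii). $H^*(L,\K_{\leq2})$ is Hodge--Tate. The same holds for the open subset of $L$ where some further off-diagonal entries, or rows, are required to be non-zero.
\end{lem}

\begin{proof}
(i). Take $s=2$. Represent $\Pi$ by vectors $w_v\in\C^2$, one for each index $v$. The equations are $\sum_iB_{vi}w_i=0$. If $w_v\neq0$ and the row $v$ is not forced to vanish, the equation at $v$ determines $B_{vv}$ and imposes
$$\sum_iB_{vi}\det(w_v,w_i)=0.$$
These conditions say that $B_{vi}\det(w_v,w_i)$ is a flow on the graph of allowed entries with $\det(w_v,w_i)\neq0$. If $w_v=0$, the equation at $v$ involves entries which occur in no other equation, and its rank is the rank of the neighbouring vectors $w_i$. The total rank thus depends only on the matroid of the $w_v$. The case $s=1$ is the same, without the flow condition.

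(ii). For $s\leq2$, the matroid strata are products of tori and spaces $\mathfrak M_{0,m}$. Hence $H_c^*(\rho_s^{-1}(L))$ is Hodge--Tate. Now $\IC_1$ is a summand of $R\rho_{1*}\Q$. Transversally to the corank $3$ stratum, $Y_2$ is $\C^3/\pm1$, which is rationally smooth, while the fibre of $\rho_2$ is $\Pro^2$. By the decomposition theorem, $\IC_3(-1)[-2]$ is a summand of $R\rho_{2*}\Q$. Proper base change and duality give the first assertion. The second follows from the long exact sequences for open and closed subsets.
\end{proof}

\begin{cor}\label{corupper}
The off-diagonal types of $H(G)$ satisfy $p\leq N-3$.
\end{cor}

\begin{proof}
Map $\A^N$ to $S$ by the reduced Laplacian. A potential $w$ on the vertices lies in the kernel if and only if $x_{uv}(w_u-w_v)$ is a flow. The rank of this condition on $x$ depends only on the partition of $V$ by the values of $w$. The same is true on each coordinate subspace. As in the lemma, $H^*(\Gm^N,\K_{\leq1})$ is Hodge--Tate. Apply \eqref{hodge} with $k\geq2$ to $H^N(\Gm^N,\K)=H(G)(-1)$.
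\end{proof}

\subsection{Torus actions}
Let a torus $T$ act on $X$, and on $S$ by congruence, with $f$ equivariant. Equivariant cohomology is computed on smooth approximations to the Borel construction. So \eqref{wt} holds for $H^m_T$. If $H^*(X,\mathcal N)$ is Hodge--Tate, then so is $H^*_T(X,\mathcal N)$. The analogue of \eqref{hodge} has an error term.

\begin{lem}\label{lemtorus}
Suppose that all stabilisers have dimension at most one. Let $X^s$ be the locus where they are infinite. If $(p,q)$ is a type of $H^*_T(X,\K_{\geq3})$, then one of the following holds:

(a). $(p+i,q+i)$ is a type of $H^*(X,\K_{\geq3})$ for some $i\geq\dim T$;

(b). $|p-q|$ is a width of $H^*_c$ of a corank stratum of $X^s$.

\noindent In case (a), $p\leq\dim X-\dim T-6$.
\end{lem}

\begin{proof}
Choose subtori $1=T_0\subset\cdots\subset T_d=T$ with $\dim T_l=l$, such that $T_{d-1}$ has finite stabilisers. There are exact sequences
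$$H^{m+1}_{T_{l-1}}\longrightarrow H^m_{T_l}(-1)\longrightarrow H^{m+2}_{T_l}.$$
A type of $H^m_{T_l}$, raised by $(1,1)$, therefore occurs in one of the outer terms. For $l<d$ the groups $H^m_{T_l}$ vanish in large degree. Iterating, we reach either (a) or a type of the same width in $H^m_T$ with $m$ arbitrarily large. In large degree, $H^m_T$ equals cohomology with supports in $X^s$. Its widths occur in ordinary cohomology with supports in $X^s$, which is dual to $H_c^*(X^s,f^*\K_{\geq3}^\vee)$. This gives (b). The last assertion is \eqref{hodge}.
\end{proof}

\section{Completion and the lower bound}\label{seccomp}

\subsection{A vertex at infinity}
Let $G$ be simple and connected. For $A\subset V$, let $\X_A$ be the space of symmetric matrices indexed by $V\cup\{\infty\}$, of the form
$$B=\begin{pmatrix}B'&u\\u^t&\beta\end{pmatrix},\qquad u\in\A^A,\quad (u,\beta)\neq0 .$$
Here the diagonal of $B'$ is arbitrary, and an off-diagonal entry of $B'$ is non-zero exactly when it corresponds to an edge of $G$. The vector $u$ vanishes outside $A$. Let $\U_A\subset\X_A$ be the invertible locus, and let $\partial\,\U_A$ be the union of the $\U_{A'}$ with $A'\subsetneq A$.

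The torus $T=\Gm^V\times\Gm$ acts by $B_{vi}\mapsto t_vt_iB_{vi}$. Since $G$ is connected and the last row is non-zero, stabilisers have dimension at most one. Put
$$n_A=\dim\X_A-\dim T=N+|A|,\qquad C_A=H_T^{n_A}(\U_A).$$
For $v\in V$, let $O_v$ be the space of blocks $B'$ of corank exactly one whose kernel vector $w$ has $w_v\neq0$.

\begin{prop}\label{propapex}
For $A\neq\emptyset$ there is an isomorphism
$$H^{n_A}_T(\U_A,\partial\,\U_A)\cong H^{N-1}_{\Gm^V}\Big(\bigcap_{v\in A}O_v\Big)(-1).$$
For $A=V$, the right-hand side is $H(G)(-1)$.
\end{prop}

\begin{proof}
The relative cohomology is computed by the total complex of the $R\Gamma_T(\U_{A'})$, for $A'\subset A$, placed in degree $|A\setminus A'|$. Decompose each $\U_{A'}$ according to whether $B'$ is invertible.

Where it is, we may use $\det B\in\Gm$ as a coordinate in place of $\beta$. This open part is a product of $\A^{A'}$ with a space independent of $A'$. Its contribution to the total complex is acyclic.

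Where it is not, $B$ is invertible if and only if $B'$ has corank one and $u\cdot w\neq0$. The corank one blocks form a smooth divisor, because the diagonal of $B'$ is free. So the closed part is a smooth divisor in $\U_{A'}$. Its quotient by the last factor $\Gm$ is a bundle of affine spaces over $\bigcup_{v\in A'}O_v$. By Mayer--Vietoris, the total complex formed from these unions computes the cohomology of $\bigcap_{v\in A}O_v$, with degrees raised by $|A|-1$. The Gysin map raises degrees by two more and twists by $(-1)$.

If all $w_v$ are non-zero, rescale so that $w$ is constant. Then $B'$ is a Laplacian of $G$ with $\Theta_G\neq0$. The remaining torus consists of scalars, and acts by rescaling the Laplacian. Its equivariant cohomology with rational coefficients is that of $U_G$.
\end{proof}

It follows that $H(G)(-1)$ has a filtration, increasing with $|A|$, whose graded pieces are subquotients of sums of the $C_A$. The first step is the image of $C_\emptyset$.

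\subsection{The lower bound}
\begin{prop}\label{propgap}
Every off-diagonal type $(p,q)$ of $C_A$ has $q\geq9$. If $q=9$, then $p=n_A-6$.
\end{prop}

\begin{proof}
By lemma \ref{lemtate}, $(p,q)$ is a type of $H_T^{n_A}(\X_A,\K_{\geq3})$. So $p+q\geq n_A+3$ by \eqref{wt}. In case (a) of lemma \ref{lemtorus} we have $p\leq n_A-6$, and the result follows.

Consider case (b). A one-parameter subgroup fixing $B$ has opposite non-zero weights at the two ends of each edge of $G$. So $B$ is the adjacency matrix of a weighted bipartite graph with at most $n_A$ edges, possibly together with an isolated diagonal entry $\beta$. The locus $\X_A^s$ is a union of coordinate tori of this kind. Lemma \ref{lemrank} gives $p-q\leq n_A-18$, and hence $q>9$.
\end{proof}

Propositions \ref{propapex} and \ref{propgap} and corollary \ref{corupper} prove theorem \ref{thmgraph} (i).

\begin{lem}\label{lemempty}
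The image of $C_\emptyset$ in $H(G)(-1)$ has no type $(p,9)$ with $p>9$.
\end{lem}

\begin{proof}
Such a type has weight $N+3$ by proposition \ref{propgap}. The map is an iterated connecting homomorphism, so it factors through the group in proposition \ref{propapex} for $A=\{v\}$. On $O_v$, the block indexed by $V\setminus v$ is invertible and determines $B'_{vv}$ together with the other entries. Thus $O_v$ is the product of a torus and the space of invertible matrices with pattern $G\setminus v$. By lemma \ref{lemtate} and \eqref{wt}, the off-diagonal types of $H^{N-1}_{\Gm^V}(O_v)(-1)$ have weight at least $N+4$.
\end{proof}

\section{Vertices of small degree}\label{secdeg}

In this section $G$ is reduced, $A\neq\emptyset$ and $n=n_A$.

\begin{prop}\label{propdeg}
Suppose that $C_A$ has a type $(p,9)$ with $p>9$. Then $|A|\geq4$, and every vertex outside $A$ has degree at least $4$.
\end{prop}

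\subsection{Deficient spaces}
Consider smooth varieties $X$ with an action of a torus $T$ and an equivariant map as in \S\ref{secdet}.

\begin{defn}
The space $X$ is \emph{deficient} if, for all $m$, every off-diagonal type $(p,q)$ of $H^m_T(X,\K_{\geq3})$ of weight exactly $m+3$ satisfies
$$p\leq\dim X-\dim T-7\qquad\text{or}\qquad p-q\leq n-16.$$
\end{defn}

The type in proposition \ref{propdeg} is $(n-6,9)$, which satisfies neither inequality. It therefore suffices to show that $\X_A$ is deficient if $|A|\leq3$, or if some vertex outside $A$ has degree $3$.

We use three observations.
\begin{enumerate}
\item An invariant open subset of a deficient space is deficient. Indeed, the cokernel of restriction in degree $m$ is built from groups $H_T^{m+1-2c}(\Sigma,\K_{\geq3})(-c)$, with $\Sigma$ smooth of codimension $c$. These have weights at least $m+4$.
\item A space stratified by smooth invariant deficient subvarieties is deficient. This follows from the Gysin sequences.
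\item Suppose that $X=X'\times\A^1$ or $X'\times\Gm$ equivariantly, and that the matrix is congruent, algebraically and equivariantly, to one defined on $X'$. Suppose that lemma \ref{lemtorus} applies to $X'$, and that the positive widths in case (b) are at most $n-16$. Then $X$ is deficient. For $\A^1$, the cohomology is that of $X'$, whose dimension is smaller by one. For $\Gm$, apply (1).
\end{enumerate}

\subsection{Rows with at most two neighbours}
Let $|A|\leq3$. Stratify $\X_A$ by the vanishing of $\beta$ and of the entries of $u$. For one fixed $a\in A$, merge the stratum $u=0$ with the stratum where $\beta\neq0$ and $u$ has support $\{a\}$. We claim that every stratum where $u$ has at most two non-zero entries is deficient.

Suppose first that $\beta\neq0$. Then $B$ is congruent to $(B'-uu^t/\beta)\oplus(\beta)$. Take the diagonal entries of this matrix as coordinates. If $u$ has support $\{a,b\}$, also replace the coordinate $u_b$ by $u_au_b/\beta$. In every case the new matrix is independent of one coordinate $u_a$, which ranges over $\Gm$, or over $\A^1$ on the merged stratum.

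Suppose next that $\beta=0$. Adding multiples of the last row and column to the others changes $B'$ by $uz^t+zu^t$. If $u$ has support $\{a\}$, this changes $B'_{aa}$ arbitrarily. If it has support $\{a,b\}$, the choice $z=s(u_a,-u_b)$ changes $(B'_{aa},B'_{bb})$ by $2s(u_a^2,-u_b^2)$ and fixes the other entries. In both cases we can set $B'_{aa}$ to zero, and split off a factor $\A^1$.

In each case $X'$ has at most $n$ off-diagonal coordinates, two of which may contribute to the same entry. Its stabilisers are as in the proof of proposition \ref{propgap}. Lemma \ref{lemrank} and (3) prove the claim.

\subsection{Rows with three neighbours}
Two cases remain. In the first, $v=\infty$, $|A|=3$, and $\Sigma\subset\X_A$ is the open set where all three entries of $u$ are non-zero. In the second, $v\in V\setminus A$ has degree three, and $\Sigma=\X_A$. By (2), the following lemma completes the proof of proposition \ref{propdeg}.

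\begin{lem}
In both cases $\Sigma$ is deficient.
\end{lem}

\begin{proof}
Let $a,b,c$ be the neighbours of $v$, and let $y\in\Gm^3$ be the corresponding entries of the row $v$. Let $\B$ be the space of all coordinates other than this row and $B_{aa},B_{bb},B_{cc}$. The torus $T'=T/\Gm$, obtained by omitting $t_v$, acts on $\B$ with stabilisers of dimension at most one. In the second case this uses the connectedness of $G\setminus v$.

\emph{Step 1: a star-triangle transformation.} Eliminating the index $v$ gives the Lagrangian
$$\Lambda=\big\{\big(z,\ \mathrm{diag}(B_{aa},B_{bb},B_{cc})z+sy\big):\ y\cdot z+B_{vv}s=0\big\}\subset\C^3\oplus\C^3.$$
It determines the seven coordinates up to $t_v$. If $B_{vv}\neq0$, this is read off from the three entries $y_iy_k/B_{vv}$. If $B_{vv}=0$, it determines the plane $y^\perp$ and the restriction of the diagonal form to it. That restriction determines the form, since $y\in\Gm^3$. We obtain an injective map between smooth varieties of equal dimension, hence an open immersion
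$$\Sigma/\Gm\hookrightarrow X:=\LG(3,6)\times\B.$$
Elimination of $v$ is a symplectic reduction. On matrices whose row $v$ is non-zero, it is a smooth map to a smaller Lagrangian Grassmannian which preserves corank. So it respects the complexes $\K_k$. By (1) it suffices to prove that $X$ is deficient.

A point of $\B$ defines a matrix $B_0$ without the index $v$, with zeros in the three omitted diagonal positions. Let $J$ be the set of its indices other than $a,b,c$. Let $K$ be the space of vectors in $\ker B_0$ supported on $J$, and put
$$\Lambda_0=\{(z_{abc},-(B_0z)_{abc}):\ (B_0z)_J=0\}.$$
This is Lagrangian, and the corank at a point of $X$ is
\begin{equation}\label{corank}
\dim K+\dim(\Lambda\cap\Lambda_0).
\end{equation}

\emph{Step 2: a better Hodge bound.} Let $Y\subset X$ be the locus of corank at least $5$. By \eqref{corank}, it maps properly onto $Z=\{\dim K\geq2\}\subset\B$, with Schubert varieties as fibres. The variety $\widetilde Z$ of points of $Z$ with a plane $\Pi\subset K$ also maps properly onto $Z$, with Grassmannians as fibres. In both cases $R^0$ is $\Q_Z$. The higher direct images are, on strata, sums of $\Q(-i)$ with $i\geq1$.

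Hence $H_c^*(Y)$, $H_c^*(Z)$ and $H^*_c(\widetilde Z)$ have the same types of the form $(p,0)$. But $H_c^*(\widetilde Z)$ is Hodge--Tate. This follows from lemma \ref{lemtate} (i), restricted to the matroid strata where $w_a=w_b=w_c=0$. So every off-diagonal type of $H_c^*(Y)$ has $q\geq1$.

The same then holds for $H_c^*(X,f^*\IC_5)$, because the higher cohomology sheaves of $\IC_5$ have positive type. By duality, the off-diagonal types of $H^*(X,\K_3)$ have $p\leq\dim X-7$. For $\K_k$ with $k\geq4$ this follows from \eqref{hodge}. Case (a) of lemma \ref{lemtorus} therefore gives $p\leq\dim X-\dim T'-7$.

\emph{Step 3: infinite stabilisers.} Cover $\LG(3,6)$ by its eight standard charts, indexed by subsets $I\subset\{a,b,c\}$. On the chart $I$, the corank is that of the following symmetric matrix. For each $i\in I$, add to $B_0$ a new index $i'$, joined to $i$ by the entry $1$. Then add an arbitrary symmetric block on the three indices $i'$ (for $i\in I$) and $i$ (for $i\notin I$).

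At a point with infinite stabiliser the support is again bipartite, apart possibly from an isolated entry $\beta$. It has at most $n-3$ edges from $\B$, three edges $ii'$, and two edges in the block. Allowing the entries $ii'$ to vary in $\Gm$ only multiplies each stratum by a torus. By lemma \ref{lemrank}, the positive widths in case (b) are at most $(n+2)-18$.
\end{proof}

\begin{cor}\label{cordeg}
Under the hypotheses of theorem \ref{thmgraph} (ii), $p=N-3$ and $N\geq2r$. If $N=2r$, then all degrees are at most $4$.
\end{cor}

\begin{proof}
By lemma \ref{lemempty}, $(p+1,9)$ is a type of some $C_A$ with $A\neq\emptyset$. Proposition \ref{propgap} gives $p=N+|A|-7$. So $|A|\leq4$ by corollary \ref{corupper}, and $|A|=4$ by proposition \ref{propdeg}. Summing degrees gives $2N\geq 3\cdot4+4(r-3)=4r$. Equality forces degree $3$ on $A$ and degree $4$ elsewhere.
\end{proof}

\section{Extremal classes and the Feynman form}\label{secforms}

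In this section $G$ is reduced and $N\geq2r$. In particular $r\geq3$. Put $n=N-1$ and $\Theta=\Theta_G$. Let $\Pro^n$ have coordinates $x_e$ and standard form $\Omega$, and let $X_\Theta\subset\Pro^n$ be the zero locus of $\Theta$. It is reduced, since $\Theta$ has degree at most one in each variable. If $N=2r$, then $\omega_G=\pm\Omega/\Theta^2$.

\subsection{Hodge ideals}
Let $Z=\{g=0\}$ be a reduced divisor in a smooth variety of dimension $n$. Its Hodge ideals are defined by $F_k\Or(*Z)=I_k(Z)\,g^{-k-1}$. We need three facts.
\begin{enumerate}
\item[(H1)] Let $\pi$ be a log resolution which is an isomorphism away from $Z$, and let $E$ be the reduced preimage of $Z$. Let $\mathcal D_{\leq k}$ denote differential operators of order at most $k$. Then $\Omega^n\otimes F_2\Or(*Z)$ is the image of $R^n\pi_*$ of the complex
$$\Omega^{n-2}(\log E)\to\Omega^{n-1}(\log E)\otimes\pi^*\mathcal D_{\leq1}\to\Omega^n(\log E)\otimes\pi^*\mathcal D_{\leq2},$$
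placed in degrees $n-2,n-1,n$. This is the definition in \cite{MP1}.
\item[(H2)] If $f$ is a morphism of smooth varieties and $f^*Z$ is a reduced divisor, then $I_k(f^*Z)$ is contained in the pull-back of $I_k(Z)$. On a product of two varieties, the filtration $F$ for the union of two pulled-back divisors is the exterior product of the two filtrations \cite{MP1,MP2}.
\item[(H3)] At an ordinary double point of a surface, with maximal ideal $\mathfrak n$, one has $I_1\subset\mathfrak n$ and $I_2\subset\mathfrak n^2$. This is a case of Saito's formula for weighted homogeneous singularities \cite{Sa2}.
\end{enumerate}
The symmetric determinant has a transversal singularity of this kind along the corank two stratum. So for $k=1,2$, the elements of $I_k(Y_1)$ vanish to order $k$ along $Y_2$.

\begin{lem}\label{lemunique}
A global section of $\Omega^n\otimes F_2\Or(*X_\Theta)$ on $\Pro^n$ is zero if $N>2r$, and is a multiple of $\omega_G$ if $N=2r$.
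\end{lem}

\begin{proof}
Write it as $Q\,\Omega/\Theta^3$, with $\deg Q=3r-N\leq r$. Let $x_0$ be a smooth point of $X_\Theta$. There the reduced Laplacian has a one-dimensional kernel, spanned by $w$. The points whose Laplacian kills $w$ form a linear space $L\ni x_0$, of dimension at least $N-r-1>0$.

In a basis beginning with $w$, the Laplacian on $L$ is $0\oplus B''$. The polynomial $g=\det B''$ has degree $r-1$ and is non-zero at $x_0$. A function on $S$ vanishing to order two along $Y_2$ restricts, on the space of all matrices $0\oplus B''$, to a multiple of $(\det B'')^2$. By (H2), $g^2$ divides $Q|_L$. Since $2r-2>r$, we get $Q|_L=0$, and so $Q(x_0)=0$. Thus $\Theta$ divides $Q$, and the quotient has degree $2r-N$.
\end{proof}

\subsection{Representing classes by forms}
Choose a smooth projective toric variety $P$, with boundary $D$, and a birational toric map $P\to\Pro^n$ which is an isomorphism away from $X_\Theta$. We require the closure $Y$ of $X_\Theta\cap\TT_G$ to contain no orbit. We also require, for every $\gamma$ with $0<r_\gamma<r$, a component $D_\gamma$ of $D$ on which the variables of $\gamma$ tend to infinity together. This is achieved by blowing up the ideal of the monomials of $\Theta$ and subdividing the fan. All centres lie over $X_\Theta$.

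Let $D_0$ be the strict transform of the coordinate hyperplanes. For $\Delta\in\{\emptyset,D_0,D\}$, remove from $P$ the divisor $Y$ and the components of $D$ outside $\Delta$. Let $H_\Delta$ be the cohomology in degree $n$ of what remains, relative to $\Delta$. Then
$$H_\emptyset=H(G),\qquad H_{D_0}=H^n\big(\Pro^n\setminus X_\Theta,\ \{\textstyle\prod x_e=0\}\big),\qquad H_D=\mot_G,$$
the last by excision. In each case the cohomology in degree $n+1$ vanishes. The first two spaces are affine. For the third, contract $P$ to the toric variety of the Newton polytope of $\Theta$. This polytope has dimension $n$ because $G$ is $2$-connected. The contraction preserves relative cohomology and makes $Y$ ample.

Let $\theta_1,\ldots,\theta_n$ be invariant vector fields on $\TT_G$, dual to $d\log z_1,\ldots,d\log z_n$ for a basis of characters $z_i$. Let $\mathcal M$ be the logarithmic variation on $\TT_G$ with bundle and connection
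$$\Or\otimes\C[\theta]/(\theta)^3,\qquad d+\sum_i d\log z_i\cdot\theta_i.$$
Each $\theta_i$ has type $(-1,-1)$. Define $\widehat H_\Delta$ like $H_\Delta$, with coefficients in $\mathcal M$ extended by zero along $\Delta$. By the vanishing above, $\widehat H_\Delta\to H_\Delta$ is surjective.

\begin{lem}\label{lemforms}
To each $\kappa\in F^{n-2}\widehat H_\Delta$ one can attach an $n$-form $\xi(\kappa)$ on $P\setminus Y$. The assignment is linear, is compatible with shrinking $\Delta$, and has the following properties.

(i). The form is regular along $\Delta$ and has at most logarithmic poles along the rest of $D$. It represents the image of $\kappa$ in $H_\Delta$.

(ii). It is a section of $\Omega^n\otimes F_2\Or(*X_\Theta)$ on $\TT_G$. If $\Delta\supset D_0$, this holds on all of $\Pro^n$.

(iii). Its residue on a component $D'$ of $D$ is $\xi(\mathrm{Res}\,\kappa)$, formed on the toric variety $D'$ with $\Delta=\emptyset$. In particular the residue lies in $F_2$ on the open orbit of $D'$.
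\end{lem}

\begin{proof}
Let $\widetilde P\to P$ be a log resolution of $Y+D$ which is an isomorphism away from $Y$. Let $\widetilde D$ be the reduced preimage of $Y+D$, and $\widetilde\Delta$ the strict transform of $\Delta$. Put $\mathcal A^i=\Omega^i_{\widetilde P}(\log\widetilde D)(-\widetilde\Delta)$. The complex $\mathcal A^\bullet\otimes\C[\theta]/(\theta)^3$ computes $\widehat H_\Delta$ with its Hodge filtration. Its step $F^{n-2}$ is
$$\mathcal C=\big[\mathcal A^{n-2}\to\mathcal A^{n-1}\otimes\C[\theta]_{\leq1}\to\mathcal A^n\otimes\C[\theta]_{\leq2}\big].$$
By degeneration of the Hodge spectral sequence, $H^n(\widetilde P,\mathcal C)=F^{n-2}\widehat H_\Delta$.

Let $\theta_i$ act on $n$-forms by minus the Lie derivative. On $P\setminus Y$ this gives a map $\mathcal C\to\mathcal A^n[-n]$. It is a quasi-isomorphism. Indeed, the $d\log z_i$ form a frame there, and the graded complex for the order filtration is a Koszul complex. Define $\xi(\kappa)$ by restricting $\kappa$ to $P\setminus Y$. The restricted class is represented by $\xi(\kappa)\otimes1$, which proves (i).

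The $\theta_i$ extend to vector fields on $\Pro^n$. So $\mathcal C$ maps to the complex in (H1) over $\TT_G$. If $\Delta\supset D_0$, the sections of $\mathcal A^\bullet$ have poles only over $X_\Theta$, and the map extends over $\Pro^n$. This proves (ii).

For (iii), take residues along the strict transform of $D'$, and reduce modulo the invariant vector field which vanishes on $D'$. This maps $\mathcal C$ to the corresponding complex for $D'$, and commutes with the action on forms of top degree.
\end{proof}

\subsection{Proof of theorem \ref{thmgraph} (ii)}
By corollary \ref{cordeg}, $N\geq2r$ and $p=n-2$. Let $\eta\in I^{p,8}H(G)$ be non-zero.

\emph{Step 1: $\eta$ lifts to $H_{D_0}$.} Lift $\eta$ to $\kappa\in I^{p,8}\widehat H_\emptyset$. Its residue along $x_e=0$ lies in $I^{p-1,7}H^{n-1}(U_{G\setminus e},\mathcal M)$. If this space were non-zero, $H(G\setminus e)$ would have an off-diagonal type $(p-1+i,7+i)$ with $i\geq0$. The graph $G\setminus e$ is simple and connected, with $N-1$ edges. So theorem \ref{thmgraph} (i) requires both $i\geq1$ and $p-1+i\leq N-4=p-1$, which is impossible.

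By lemma \ref{lemforms} (iii), the form $\xi(\kappa)$ is regular on $\Pro^n\setminus X_\Theta$. It has top degree, so it defines a class in $H_{D_0}$ lifting $\eta$.

\emph{Step 2: $\eta$ is a multiple of $[\omega_G]$.} By exactness of $I^{p,8}$, we can now lift $\eta$ to $\kappa'\in I^{p,8}\widehat H_{D_0}$. The form $\xi(\kappa')$ is non-zero. Lemmas \ref{lemforms} (ii) and \ref{lemunique} show that $N=2r$ and that $\xi(\kappa')$ is a multiple of $\omega_G$. By corollary \ref{cordeg}, all degrees of $G$ are at most four.

\emph{Step 3: $G$ is primitive.} Only subgraphs with $0<r_\gamma<r$ need to be considered. If $t$ is a local equation of $D_\gamma$, the leading term of $\omega_G$ is
$$\pm\, t^{2r_\gamma-N_\gamma}\,\frac{dt}t\wedge\frac{\prod_e x_e}{\Theta_\gamma^2\,\Theta_{G/\gamma}^2}\,\nu,$$
where $\nu$ is the invariant volume form of the orbit. By lemma \ref{lemforms} (i), $N_\gamma\leq2r_\gamma$. Suppose that equality holds. Then $\Theta_\gamma^{-2}\Theta_{G/\gamma}^{-2}$ lies in $F_2$ on $\TT_\gamma\times\TT_{G/\gamma}$, by lemma \ref{lemforms} (iii).

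The graph $G/\gamma$ is bridgeless of positive rank, so $\Theta_{G/\gamma}$ is not a monomial. It has a zero on the torus, where $\Theta_{G/\gamma}^{-2}\notin F_0$.

The simple graph $\gamma$ has more than $2r_\gamma-1$ edges, so it contains a subdivision of $K_4$. We claim that its reduced Laplacian has corank at least two somewhere on $\TT_\gamma$. For $K_4$ itself take $x_{ik}=-w_iw_k$, where the $w_i$ are non-zero with sum zero. Realise these values on the subdivision by conductances in series. Attach the other vertices of its component by trees, and give the remaining edges conductance zero. Near this point, the Schur complement onto the four branch vertices is a submersion to the Laplacians of $K_4$, already in the variables of the subdivision. So the point can be moved into the torus without changing its corank. This proves the claim.

By (H2) and (H3), $\Theta_\gamma^{-2}\notin F_1$ at such a point. The product filtration in (H2) now shows that $\Theta_\gamma^{-2}\Theta_{G/\gamma}^{-2}\notin F_2$, a contradiction.

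\emph{Step 4: the relative class.} Since $G$ is primitive, $\omega_G$ defines a class in $H_D=\mot_G$. Hence $\eta$ lifts to $\mot_G$, and by exactness to some $\kappa''\in I^{p,8}\widehat H_D$. As in step 2, $\xi(\kappa'')$ is a non-zero multiple of $\omega_G$. It represents the image of $\kappa''$ in $\mot_G$. Therefore $[\omega_G]\in I^{p,8}\mot_G$. \qed

\section{Passage to motivic periods}\label{secperiods}

The motive $\mot_G$ involves the cohomology of its open faces in many degrees, while theorem \ref{thmgraph} concerns only the top degree. We remove the other degrees by adjoining logarithms. This is a cohomological form of analytic regularisation.

\subsection{Logarithmic coefficients}
On a torus with character lattice $M$, let $\LL_1$ be the Kummer extension of $M\otimes\Q(-1)$ by $\Q$. Put $\LL=\varinjlim_m\mathrm{Sym}^m\LL_1$. Its local sections are polynomials in the logarithms of characters. It contains $\Q$, and $\LL/\Q$ is built from constant sheaves $\Q(-i)$ with $i\geq1$. On a product of tori, $\LL$ is the exterior product. On $\Gm$, the logarithm of the monodromy is surjective with kernel $\Q$, so
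\begin{equation}\label{logcoh}
R\Gamma(\Gm,\LL)=\Q,\qquad R\Gamma_c(\Gm,\LL)=\Q[-1].
\end{equation}
For any graph with at least one edge, put $\HH(G)=H^{N-1}(U_G,\LL)$. By right exactness, each of its types is a type of $H(G)$ raised by $(i,i)$ with $i\geq0$. In the cokernel of $H(G)\to\HH(G)$ only $i\geq1$ occurs.

\begin{lem}\label{lemsp}
Suppose that $N\geq2$ and $G$ is not reduced. Then every type of $\HH(G)$ is a type of $\HH(G')$ raised by $(i,i)$, where $i\geq1$ and $G'$ has fewer edges.
\end{lem}

\begin{proof}
If $G$ has a tadpole or is not $2$-connected, then $U_G$ is stable under a one-dimensional subtorus. So $\HH(G)=0$ by \eqref{logcoh} and Artin vanishing.

Otherwise two edges are in series or in parallel. The equation of $U_G$ depends on their variables $y_1,y_2$ only through $y_1+y_2$. Here we use the $\alpha_e$ in the first case and the $x_e$ in the second. Let $Z\subset U_G$ be the divisor $y_1+y_2=0$. There is an exact sequence
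$$H^{N-3}(Z,\LL)(-1)\longrightarrow\HH(G)\longrightarrow H^{N-1}(U_G\setminus Z,\LL).$$
Either $Z$ is empty, or $Z=U_{G''}\times\Gm$ for a minor $G''$ with $N-2$ edges. By \eqref{logcoh}, the first term is then a sum of copies of $\HH(G'')(-i)$ with $i\geq1$.

Next, $U_G\setminus Z=U_{G'}\times C$, where $G'$ has the two edges merged and $C=\Pro^1\setminus\{0,1,\infty\}$ has coordinate $t=y_1/(y_1+y_2)$. On the fibre over $t$, the coefficient is a successive extension of twists by $\Q(-i)$, $i\geq0$, of a translate of the sheaf $\LL$ for $G'$. The top cohomology groups of all these translates form a union of unipotent variations on the torus. Its fibre at the identity is $\HH(G')$. So the top direct image on $C$ is built from constant variations with the types of $\HH(G')(-i)$. Finally, $H^1(C,-)$ is right exact and $H^1(C)=\Q(-1)^2$.
\end{proof}

\begin{cor}\label{corH}
If $N=1$, then $\HH(G)=\Q$. If $N\geq2$, every type of $\HH(G)$ has $p,q\geq1$, and every off-diagonal type has $q\geq8$. For $p>8$, the space $I^{p,8}\HH(G)$ vanishes unless $G$ is as in theorem \ref{thmgraph} (ii). In that case it is spanned by the image of $[\omega_G]\in I^{p,8}\mot_G$.
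\end{cor}

\begin{proof}
For reduced $G$, use theorem \ref{thmgraph} and the fact that $H(G)$ has weights at least $N-1>0$. For other graphs, use lemma \ref{lemsp} and induction.
\end{proof}

\subsection{Proof of theorems \ref{thmA} and \ref{thmB}}
Fix a graph $G$. Let $U=P^G\setminus Y_G$, let $j:U_G\to U$ be the inclusion, and put $n=N-1$. The inclusion $\Q\subset\LL$ induces
$$\iota:\mot_G=H^n(U,j_!\Q)\longrightarrow H^n(U,j_!\LL).$$
The de Rham realisation of $\LL$ is defined over $\Q$, so $\ker\iota$ is a subobject in the category of realisations. The interior of the Feynman polytope $\sigma_G$ is contractible. On it, the local system $\LL$ retracts onto $\Q$. So the functional $\sigma_G$ factors through $\iota$. By \S\ref{ssmot}, every class in $\ker\iota$ has vanishing motivic period.

An orbit $O$ of codimension $c$ has a toric neighbourhood $\A^c\times O$. By contraction along $\A^c$ and \eqref{logcoh}, the exceptional restriction of $j_!\LL$ to $O$ is $\LL_O[-c]$. Let $E_k$ be the cohomology of $j_!\LL$ on $U$ in degree $n$, with supports in the orbits of dimension at most $k$. Then $E_{-1}=0$, and $E_n$ is the target of $\iota$. By the K\"unneth formula there are exact sequences
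\begin{equation}\label{faces}
E_{k-1}\longrightarrow E_k\longrightarrow\bigoplus_{\dim O=k}\ \bigotimes_i\HH(\gamma_i),
\end{equation}
where $O\setminus Y_G=\prod_iU_{\gamma_i}$.

An off-diagonal type of a tensor product involves an off-diagonal type of some factor. By corollary \ref{corH}, all off-diagonal types of $E_n$ therefore have $q\geq8$. The image of $\mot_G$ in $\FP_{0,0}$ is a subquotient of $E_n$. This proves theorem \ref{thmA}.

Now let $p>8$. By corollary \ref{corH}, an orbit contributes the type $(p,8)$ to \eqref{faces} only if all the $\gamma_i$ but one are single edges. The remaining graph $\gamma$ is a primitive $\phi^4$ graph with $p+3$ edges. The contribution is spanned by the image of $[\omega_\gamma]\in I^{p,8}\mot_\gamma$.

The face map $\mot_\gamma\to\mot_G$ is an iterated connecting homomorphism. Its composite with $\iota$ factors through cohomology with supports in the closure of $O$, and hence through $E_k$. On the last term of \eqref{faces} it induces the natural map $\mot_\gamma\to\HH(\gamma)$, up to sign. By induction on $k$, the space $I^{p,8}E_k$ is spanned by the images of such classes $[\omega_\gamma]$.

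Hence every class in $I^{p,8}\mot_G$ is, modulo $\ker\iota$, a linear combination of their images under face maps. Its motivic period is the corresponding combination of the $I^{\mm}_\gamma$. Each of these amplitudes lies in $I^{p,8}\FP_{0,0}$. By theorem \ref{thmA}, this space is $\mathcal E_p\otimes\C$. The amplitudes are defined over $\Q$, so they span $\mathcal E_p$. This proves theorem \ref{thmB}. \qed

Corollary \ref{corC} follows, since a representation $R$ is the de Rham realisation of a subobject, and theorem \ref{thmA} gives $(F^pR\cap W_{p+8}R)\otimes\C=I^{p,8}R$.

\section{Examples and further directions}\label{secfinal}

\subsection{Examples}
Let $C$ be a smooth projective curve of positive genus. By theorem \ref{thmA}, no constituent of $H^1(C)(-i)$ with $i<8$ occurs in a massless Feynman period. For the transcendental lattice of a K3 surface, the twist $i=8$ is excluded as well, because $\mathcal E_{10}=0$. Since $\FP_{0,0}$ is stable under the Galois group, these statements constrain the conjugates of amplitudes at every loop order.

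The $c_2$-invariant of the eight-loop $\phi^4$ graph $P_{8,41}$ agrees, at all primes tested, with the newform of weight $6$ and level $3$ \cite{Modular,Geom}. A motive of width $5$ at Hodge level $N-3=13$ has type $(13,8)$. This suggests that $\mathcal E_{13}\neq0$, so that the bound $8$ is sharp. It is numerical evidence only.

\subsection{Further directions}
\begin{enumerate}
\item Our results do not determine the diagonal part of $\FP_{0,0}$, where the evidence of \cite{PS} lies.
\item By Hodge symmetry, a non-zero extremal period has conjugates with a component of type $(8,p)$. Whether these lie in $\FP_{\phi^4}$ is a natural next test of the coaction conjecture. For reduced primitive $G$, lemmas \ref{lemunique} and \ref{lemforms} show that $[\omega_G]$ spans $F^{N-3}\mot_G$ whenever this space is non-zero. For $N\geq12$ such amplitudes lie in $F^9$ and cannot supply these components. The question thus turns on graphs with $F^{N-3}\mot_G=0$.
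\end{enumerate}

\section{Appendix: rank strata of bipartite graphs}

Let $\Gamma$ be a bipartite graph with $e$ edges, possibly multiple. To $x\in\Gm^e$ attach the matrix $M(x)$ whose rows and columns are the two classes of vertices. Each entry is the sum of the coordinates of the corresponding edges. The rank strata of $M$ are the corank strata of the symmetric adjacency matrix.

\begin{lem}\label{lemrank}
Every positive width in the compactly supported cohomology of a rank stratum is at most $e-18$.
\end{lem}

\begin{proof}
We use induction on $e$. Isolated vertices may be ignored. If $\Gamma$ is disconnected, the strata are unions of products, and widths add at most. If two edges are parallel, stratify by the vanishing of their sum. The pieces are strata for smaller graphs, multiplied by $\Gm$ or by $\Pro^1\setminus\{0,1,\infty\}$.

A row with one entry can be removed together with its column. A row with two entries can be removed by merging the two columns, after a monomial change of coordinates. Both operations lower the rank by one and split off a torus. The same applies to columns. We may therefore assume that $\Gamma$ is simple and connected, with all degrees at least $3$. Let it have $c$ columns and at least $c$ rows, so that $e\geq3c$.

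\emph{The case $c\geq9$.} Rescaling rows and columns preserves the strata and splits off a torus of dimension at least $17$. Each non-generic stratum is the product of this torus and a variety of dimension at most $e-18$. The generic stratum is their complement in $\Gm^e$, and satisfies the same bound.

\emph{The case $c\leq8$.} Consider the variety of pairs $(x,\Pi)$ with $\Pi\in\Gr(k,c)$ and $M(x)\Pi=0$. It is a Grassmann bundle over each rank stratum, and is isomorphic to the stratum where the kernel has dimension $k$. By descending induction on $k$, it suffices to bound its widths. By inclusion and exclusion we may let $x$ range over coordinate subspaces of $\A^e$. The rows then vary independently, and the variety is a vector bundle over each matroid stratum of $\Gr(k,c)$. It remains to show that these strata have widths at most $\max(0,3c-18)$.

By duality assume $c/2\leq k<c$. A stratum parametrises $c$ vectors spanning $\C^k$. Forget one vector which is not needed for spanning. This maps the stratum to $\Gr(k,c-1)$. The fibres are complements of unions of linear subspaces in linear spaces, so the direct images have Hodge--Tate stalks. They are equivariant for the coordinate torus.

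Choose an invariant stratification on which they are variations. Each stratum can be taken to be the product of a torus and a variety of dimension at most
$$d=\max\big(0,(k-1)(c-k-2)\big),$$
the codimension of a general orbit in $\Gr(k,c-1)$. The graded pieces of a Hodge--Tate variation have finite monodromy. So the widths are at most $d$. We have $d\leq6$ for $c=8$ and $d\leq3$ for $c=7$. For $c\leq6$ we have $d=0$, unless $(k,c)=(3,6)$.

In that last case the fibre is cut out by the lines through at most five points of $\Pro^2$. Three such lines cannot meet outside these points, since that would require six points. Hence the combinatorics of the arrangement is constant on each matroid stratum of $\Gr(3,5)\cong\Gr(2,5)$. The direct images have constant Tate graded pieces there, and these strata have Hodge--Tate cohomology. So all widths vanish.
\end{proof}

\end{document}
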